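# Eigenfunction localization and flatness for classically integrable Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toth and Zelditch conjectured that a compact manifold with integrable geodesic flow is flat if a Schrödinger operator on it has uniformly bounded eigenfunctions. They proved this for quantum integrable operators. Keeping their finiteness condition but assuming only classical integrability, we prove it on every surface other than the sphere. On the sphere we prove it unless all geodesics are closed and the spectrum clusters to infinite order. In all dimensions we prove it under a transcendence condition on one invariant torus. The main tool in general dimension is a deterministic separation property of Bohr–Sommerfeld eigenvalues. It also shows that KAM systems satisfying an explicit genericity condition are not quantum ergodic, for every potential and without excluding parameters.

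**Contents**

1. Introduction and statement of the theorems
2. Separation of the quasi-eigenvalues
3. Normal form, WKB states and caustics
4. Algebraic independence and generic tori
5. Proof of Theorems 2 and 3
6. Proof of Theorem 1

## 1. Introduction and statement of the theorems

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, and let
$$H=-\Delta_g+V,\qquad V\in C^\infty(M;\mathbb R).\tag{1.1}$$
After adding a constant, we have $H\ge1$. An *eigenbasis* is an orthonormal basis $\{\phi_j\}$ with $H\phi_j=E_j\phi_j$ and $E_1\le E_2\le\cdots$. Put $\mathcal N(E)=\#\{j:E_j\le E\}$.

The geodesic flow is *integrable* if there are smooth Poisson commuting functions $p_1=|\xi|,p_2,\dots,p_d$ on $T^*M\setminus0$, homogeneous of degree one, whose differentials are independent on a dense open set $\mathcal U$. A *Liouville torus* is a compact orbit of their joint flow in $\mathcal U$. Near such a torus $|\xi|^2=K(I)$ in action-angle variables. A torus *has caustics* if its projection to $M$ is singular somewhere.

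Toth and Zelditch [TZ1, sect. 4] conjectured that if the flow is integrable and
$$\|\phi\|_{L^\infty}\le C\|\phi\|_{L^2}\quad\text{for all eigenfunctions }\phi\text{ of }H,\tag{1.2}$$
then $g$ is flat. Our first result concerns surfaces.

**Theorem 1.** *Let $d=2$. Assume that the geodesic flow is integrable and that $\mathcal U$ has finitely many connected components.*

(a) *Unless $g$ is flat or all geodesics are closed, the following holds for every $V$, every eigenbasis and every $\epsilon>0$:*
$$\|\phi_j\|_{L^\infty}\ge E_j^{1/12-\epsilon}\quad\text{for infinitely many }j.\tag{1.3}$$

(b) *If all geodesics are closed and some eigenbasis is uniformly bounded, then the spectrum lies in a sequence of intervals with centres asymptotic to $ck^2$ and lengths $O(k^{-\infty})$.*

The condition on $\mathcal U$ holds when $p_2$ is real analytic or Morse–Bott on $S^*M$. It also follows from the finite complexity condition of [TZ1]. Indeed, each level of $p_2$ then contains finitely many singular geodesics. By the theorems of Sard and Hurewicz, the singular set has topological dimension at most one, so it cannot disconnect $S^*M$.

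**Corollary 1.** *Under the assumptions of Theorem 1, (1.2) implies that $g$ is flat, except possibly when $M=S^2$, all geodesics are closed, and the spectrum clusters as in* (b).

In general dimension we use two genericity conditions (i, ii) on the Taylor series of $K$ at one point. They are stated at the end of this section. Condition (i) says that the energy surface contains no algebraic arc through the point.

**Theorem 2.** *Let $d\ge2$, and assume that the geodesic flow is integrable and $g$ is not flat. Then some Liouville tori have caustics. If one of these satisfies* (i), *then (1.3) holds for every $V$, every eigenbasis and every $\epsilon>0$.*

Under both conditions we can describe the eigenfunctions themselves, and integrability is needed only on a Cantor set. A *KAM family* consists of a symplectic embedding $\chi:\mathbb T^d\times\Omega\to T^*M\setminus0$, with $\Omega\subset\mathbb R^d$ open and $\chi^*(\xi\,dx)-I\,d\theta$ exact, and a closed subset $\mathcal D$ of $\Omega$, such that
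$$|\xi|^2\circ\chi=K(I)+R(\theta,I),\qquad R\text{ is flat on }\mathbb T^d\times\mathcal D.\tag{1.4}$$
This is the normal form supplied by KAM theory [Pö]. Liouville tori correspond to $R=0$ and $\mathcal D=\Omega$. The tori $\Lambda_I=\chi(\mathbb T^d\times\{I\})$ are invariant for $I\in\mathcal D$. *WKB states* are the normalized semiclassical Lagrangian states on the $\Lambda_I$, recalled in sect. 3.

Take countably many KAM families, and in each a measurable subset of $\mathcal D$ on which $K$ is generic. Let $\rho$ be the proportion of the volume of $\{|\xi|<1\}$ filled by the corresponding tori.

**Theorem 3.** *Assume $\rho>0$, and fix $V$, an eigenbasis and $\eta>0$. There is $L$ with the following property. For all large $E$ there is a system of WKB states with $h=E^{-1/2}$, orthonormal up to $O(h^\infty)$, and there are subsets $S_j$ of it, depending only on $E_j$, such that*
$$\#S_j\le L,\qquad \frac1{\mathcal N(E)}\sum_{E_j\le E}\ \sum_{u\in S_j}|\langle\phi_j,u\rangle|^2\ge\rho-\eta.\tag{1.5}$$
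*If the tori have caustics, there is also $c>0$ such that*
$$\|\phi_j\|_{L^\infty}\ge cE_j^{1/12}\quad\text{on a set of }j\text{ of positive lower density.}\tag{1.6}$$

**Corollary 2.**

(a) *If $\rho>0$, no eigenbasis is quantum ergodic. Every subsequence of density one has a semiclassical measure with positive mass on a single invariant torus.*

(b) *If $\rho=1$, then for each $\eta>0$ there is $L$ such that, for large $E$, all but $\eta\mathcal N(E)$ of the $\phi_j$ with $E_j\le E$ lie within $\eta$ of a linear combination of $L$ WKB states and have eigenvalue of multiplicity at most $L$.*

(c) *Every closed manifold of dimension $d\ge2$ carries a nonempty $C^\infty$-open set of metrics for which (1.6) and the conclusion of* (a) *hold for every $V$ and every eigenbasis.*

*Motivation for the Theorems.*

The first motivation is the problem of minimal eigenfunction growth. Wang [W] showed that (1.2) holds on the square 2-torus for generic trigonometric polynomials $V$, by localizing each eigenfunction near finitely many frequencies. The conjecture is the converse problem. It is proved in [TZ1] when $H$ belongs to a commuting family of $d$ pseudodifferential operators, and [TZ2] gives growth rates in that setting under a non-degeneracy assumption. In both papers the joint eigenfunctions are localized by the commuting operators. With classical integrals alone one only has quasimodes, and a true eigenfunction might mix so many of them that their caustics are averaged out.

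Such averaging is possible. The round spheres $S^d$, $d\ge3$, have uniformly bounded eigenbases [HWZZ], so Theorem 2 is false without a condition like (i). The round $S^2$ falls under Theorem 1(b), and whether it has a bounded eigenbasis is open [DR]. The exception in Corollary 1 is closely related to the maximally degenerate Laplacians of [Z1]. We do not settle the conjecture in this exceptional case, nor for $d\ge3$ when (i) fails on every torus with caustics.

The second motivation is the problem of modes and quasimodes. KAM tori carry a positive proportion of quasimodes [CdV1, Po], and Zelditch asked for a proof that this prevents quantum ergodicity [Z2, Problem 5]. Gomes [G] obtained one for almost every member of suitable one-parameter Gevrey families. Gomes and Hassell [GH] obtained scarring on individual tori for $d=2$, again for almost every parameter. Theorem 3 applies to an individual smooth operator in any dimension, and its hypothesis involves only the classical Hamiltonian.

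*Method of the proof and genericity.*

As in [W], the obstacle is unbounded degeneracy, and it is removed by a separation property of lattice points near the energy surface. Here the surface is an arbitrary smooth one, and lower order terms perturb it in a way we do not control.

We prove that large sets of nearly equal quasi-eigenvalues force an algebraic germ into the formal energy surface. This uses the determinant method of Bombieri and Pila [BP], in the spirit of [PW] and of the algebraicity criteria in [Bo]. On surfaces we use instead Huang's theorem on rational points near hypersurfaces [Hu], which needs only curvature. Once the quasi-eigenvalues are separated, Weyl's law shows that many of their windows contain few true eigenvalues. That last step follows [Z3, GH].

Write $\hat f$ for the Taylor series of $f$ at the point under consideration. An *algebraic arc* through $x^0$ is a nonconstant $x(t)\in\mathbb C[[t]]^n$ with $x(0)=x^0$ which lies on a complex algebraic curve.

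*Definition.* $K$ is generic at $I^0$ if

(i) $\hat K$ is nonconstant along every algebraic arc through $I^0$;

(ii) $Z\hat K\neq0$ for every nonzero real vector field $Z$ with affine coefficients.

Both conditions hold if the level surface is a graph whose Taylor coefficients are algebraically independent over $\mathbb Q$ (Lemma 4.1). Lemma 4.2 gives integrable metrics on $\mathbb T^d$ with $\rho=1$.

## 2. Separation of the quasi-eigenvalues

We use two counting bounds. An algebraic set in $\mathbb C^n$ of dimension $k$ and bounded degree contains $O(T^k)$ integer points of norm at most $T$. By Pila [Pi], an irreducible one of degree $e$ contains
$$O(T^{k-1+1/e+\delta})\tag{2.1}$$
such points, with a constant depending only on $n,e$ and $\delta>0$. (If it is not defined over $\mathbb Q$, its integer points lie in a set of smaller dimension and bounded degree.)

Fix $\epsilon>0$. A *cluster sequence* consists of numbers $h=h_\nu\to0$ and nonempty sets $X_\nu$ converging to a point $x^0\in\mathbb R^n$, where $X_\nu$ lies in a translate of $h\mathbb Z^n$ and has diameter $O(h^\epsilon)$.

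It has *rank at least $k$* if, for every $D$ and all large $\nu$, some $k$ of the coordinates satisfy no nontrivial polynomial relation of degree $\le D$ on $X_\nu$. If every $k$ coordinates satisfy such a relation, then $X_\nu$ lies in an algebraic set of dimension less than $k$ and bounded degree. Hence
$$h^{k-1}\,\#X_\nu\to\infty\quad\Longrightarrow\quad\text{the rank is at least }k.\tag{2.2}$$

A function $f$ is *negligible* if, on a fixed neighbourhood of $x^0$, it is the $C^\infty$ limit of functions $f_\nu$ with $\max_{X_\nu}|f_\nu|=O(h^N)$ for every $N$.

**Lemma 2.1.** *If the rank is at least $k\ge1$ and $f_1,\dots,f_l$ are negligible, then $\mathbb R[[x-x^0]]/(\hat f_1,\dots,\hat f_l)$ has Krull dimension at least $k$.*

*Proof.* Translating the sets and the functions, we may assume $x^0=0\in X_\nu\subset h\mathbb Z^n$. Let $J=(\hat f_1,\dots,\hat f_l)$ and let $\mathfrak m$ be the maximal ideal. If the dimension is less than $k$, the Hilbert–Samuel function satisfies
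$$\dim\mathbb R[[x]]/(J+\mathfrak m^t)\le C_0t^{k-1}\qquad(t\ge1).$$
Put $s=\binom{D+k}{k}$ and $t=\lceil3D/\epsilon\rceil$, and fix $D$ so large that $C_0t^{k-1}\le s/2$.

For large $\nu$, the $s$ monomials of degree $\le D$ in some $k$ coordinates are linearly independent on $X_\nu$. Choose $s$ points of $X_\nu$ at which their determinant $\Delta$ is nonzero. Since these points lie in $h\mathbb Z^n$,
$$|\Delta|\ge h^{Ds}.\tag{2.3}$$

Let $\mathcal P$ be the space of polynomials of degree $<t$. There is a subspace $\mathcal E\subset\mathcal P$ of dimension at most $s/2$ such that the linear map
$$\mathcal E\times\mathcal P^l\to\mathbb R[[x]]/\mathfrak m^t,\qquad (e,a_1,\dots,a_l)\mapsto e+\sum a_i\hat f_i$$
is onto. It remains onto, with a uniformly bounded right inverse, when $f_i$ is replaced by $f_{i,\nu}$. Each of our monomials can therefore be written as
$$e+\sum a_if_{i,\nu}+O(|x|^t)$$
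with $e\in\mathcal E$ and $a_i\in\mathcal P$ bounded. On $X_\nu$ it equals $e+O(h^{\epsilon t})$.

Thus the matrix defining $\Delta$ differs by $O(h^{3D})$ from a bounded matrix of rank at most $s/2$. So $\Delta=O(h^{3Ds/2})$, which contradicts (2.3). ∎

**Lemma 2.2.** *Let $f_1,\dots,f_l$ be negligible. Suppose that an affine subspace $S\ni x^0$ of codimension $e$ contains no algebraic arc through $x^0$ along which all the $\hat f_i$ vanish. Then, along a subsequence, $X_\nu$ lies in an algebraic set of dimension at most $e$ and bounded degree.*

*Proof.* Let $k\ge0$ be maximal such that the rank is at least $k$. Along a subsequence, every $k+1$ coordinates satisfy a relation of bounded degree on $X_\nu$. These relations define a set $W_\nu\supset X_\nu$ of dimension at most $k$ and bounded degree. We show that $k\le e$.

Suppose $k>e$. Normalize the relations and pass to a subsequence on which they converge. The limits $Q_\sigma$ are nonzero negligible polynomials, one for each set $\sigma$ of $k+1$ coordinates. Their complex zero set $W$ again has dimension at most $k$.

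By Lemma 2.1, the $Q_\sigma$ and the $\hat f_i$ lie in a prime ideal of $\mathbb C[[x-x^0]]$ of dimension $k$. This prime is minimal over $(Q_\sigma)$, so it is the ideal of a $k$-dimensional branch of $W$ at $x^0$. The branch corresponds to a point $w$ of the normalization $\widetilde W$, and the $\hat f_i$ vanish in the completed local ring at $w$.

The preimage of $S$ in $\widetilde W$ has dimension at least $k-e\ge1$ at $w$, so it contains an algebraic curve through $w$. The normalization map is finite. Hence a branch of this curve maps to an algebraic arc in $S$ along which the $\hat f_i$ vanish, a contradiction. ∎

Let $K$ be smooth on a closed ball $B_0$ centred at $I^0\in\mathbb R^d$, and let $B_N\subset B_0$ be the concentric open ball of radius $1/N$. Call $(h,F,\Gamma)$ *$N$-admissible* if $0<h<1/N$, $F$ is smooth with $\|F-K\|_{C^N(B_0)}\le1/N$, and $\Gamma$ is a translate of $h\mathbb Z^d$.

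**Proposition 2.3.**

(a) *Assume* (i). *For every $\epsilon>0$ there is $N$ such that, for all $N$-admissible triples and all $\mu\in\mathbb R$,*
$$\#\{I\in\Gamma\cap B_N:\ |F(I)-\mu|\le h^N\}\le Nh^{-\epsilon}.\tag{2.4}$$

(b) *Assume* (i, ii). *There are $L$ and $N$ such that, for all $N$-admissible triples, at most $h^{-d+1/4}$ tuples $(I_1,\dots,I_L)$ of distinct points of $\Gamma\cap B_N$ satisfy*
$$|F(I_j)-F(I_1)|\le h^N,\qquad j=2,\dots,L.\tag{2.5}$$

*Proof.* (a) Suppose that (2.4) fails for every large $N=\nu$. Cut $B_\nu$ into $O(h^{-\epsilon})$ cubes of side $h^{\epsilon/d}$ and keep the fullest one. We obtain a cluster sequence with $\#X_\nu\to\infty$ for which $K-K(I^0)$ is negligible. By (i), Lemma 2.2 applies with $e=0$. It bounds $\#X_\nu$ along a subsequence, a contradiction.

(b) Let $\mathcal G$ be the group of invertible affine maps which fix $I^0$ and preserve $\hat K$. It is a real algebraic group, and its Lie algebra is zero by (ii). So it is finite. Put $L=\#\mathcal G+1$ and suppose that the assertion fails for every large $N=\nu$. We pass to subsequences without comment.

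Using cubes of side $h^{1/(12dL)}$ in $\mathbb R^{dL}$, we obtain a cluster sequence of tuples converging to $x^0=(I^0,\dots,I^0)$, with
$$\#X_\nu\ge ch^{-d+1/3}.\tag{2.6}$$
The functions $f_j=K(I_j)-K(I_1)$ are negligible.

*The tuples lie on an affine subspace.* By (i), Lemma 2.2 applies with $S=\{I_1=I^0\}$. So $X_\nu$ lies in an algebraic set of dimension at most $d$ and bounded degree. The components of smaller dimension contain $O(h^{1-d})$ of its points. By (2.1), the $d$-dimensional components of degree at least two contain $O(h^{-d+1/2-\delta})$ points.

We may therefore assume, keeping (2.6), that $X_\nu$ lies in a $d$-dimensional affine subspace $A_\nu$. This subspace is real, since (2.6) forces $X_\nu$ to span it. Let $A_\nu\to A$.

*The subspace is a graph of symmetries.* The linear equations of $A$ are negligible, and the rank is at least $d$ by (2.2). Lemma 2.1 gives $\hat f_j|_A=0$ for all $j$.

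Each projection $I_j:A\to\mathbb R^d$ is injective. Otherwise $A$ contains a line through $x^0$ on which $I_j$ is constant. All the $\hat K(I_l)$ are then constant on this line, contrary to (i). Hence for large $\nu$,
$$A_\nu=\{(T_{1,\nu}I,\dots,T_{L,\nu}I):I\in\mathbb R^d\},\qquad T_{1,\nu}=\mathrm{id},$$
with affine maps $T_{j,\nu}\to T_j\in\mathcal G$.

*Two symmetries coincide.* By the choice of $L$, we have $T_j=T_l=T$ for some $j\ne l$. The entries of each tuple are distinct lattice points, so $\delta_\nu=\|T_{j,\nu}-T_{l,\nu}\|\ge ch$. Let $(T_{j,\nu}-T_{l,\nu})/\delta_\nu\to Z\neq0$. Then
$$\frac{F_\nu(T_{j,\nu}I)-F_\nu(T_{l,\nu}I)}{\delta_\nu}\longrightarrow\nabla K(TI)\cdot ZI\tag{2.7}$$
in $C^\infty$ near $I^0$.

The left side is $O(h^{\nu-1})$ on the projection of $X_\nu$ to the first factor. That projection is injective, so it satisfies (2.6) and has rank $d$. By Lemma 2.1, the Taylor series of the right side of (2.7) vanishes. Thus the affine vector field $Z\circ T^{-1}$ annihilates $\hat K$, contrary to (ii). ∎

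For $\vartheta\in\mathbb Z^d$ put $\Gamma_h=h(\mathbb Z^d+\vartheta/4)$. When $d=2$, a weaker separation holds without transcendence. We use [Hu, Theorem 1] in the following form. If $\Sigma\subset\mathbb R^3$ is a compact piece of smooth surface with nonvanishing Gaussian curvature, then
$$\#\{(a,q)\in\mathbb Z^3\times\mathbb N:\ q\le Q,\ \operatorname{dist}(a/q,\Sigma)\le\delta/q\}=O(\delta Q^3+Q^{2+\epsilon}).\tag{2.8}$$

**Lemma 2.4.** *Let $d=2$ and $K=\sigma^2$, where $\sigma>0$ is smooth and homogeneous of degree one on a disc $B$. Assume that $\sigma$ is not a real multiple of an integer linear form. Then there is $c>0$ such that, for every $\epsilon>0$ and for arbitrarily small $h$, the function $h^{-2}K$ takes at least $h^{-2+\epsilon}$ values on $\Gamma_h\cap B$ at mutual distances at least $c$.*

*Proof.* Suppose first that $\sigma$ is not linear. After a change of basis of $\mathbb Z^2$ and after shrinking $B$, we have $I_1>0$ and $\sigma=I_1\kappa(I_2/I_1)$ with $\kappa'\kappa''\neq0$. Put
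$$\psi=\kappa^{-1},\qquad f(x,y)=y\,\psi(\kappa(x)/y).$$
A direct computation gives
$$\det\nabla^2f=y^{-3}\kappa^2\kappa''\psi'\psi''\neq0.$$

Let $I,I'\in\Gamma_h\cap B$ satisfy $|K(I)-K(I')|\le h^2$. The integer vectors $n=4I/h$ and $n'=4I'/h$ satisfy $|\sigma(n)-\sigma(n')|\le Ch$. Hence
$$n_2'/n_1=f(n_2/n_1,\,n_1'/n_1)+O(h/n_1).$$
By (2.8), with $\delta=Ch$ and $Q=C/h$, there are $O(h^{-2-\epsilon})$ such pairs. There are at least $ch^{-2}$ points $I$. By Cauchy–Schwarz, the values $h^{-2}K(I)$ meet at least $ch^{-2+\epsilon}$ intervals $[l,l+1)$. Keep every second interval and rename $\epsilon$.

Now let $\sigma=\omega\cdot I$ with $\omega_2/\omega_1$ irrational, and shrink $B$ to diameter less than one. Take $h=1/q$, where $q$ is a continued fraction denominator of $\omega_2/\omega_1$. For $m\in\mathbb Z^2\setminus0$ with $|m_2|<q$ we have $|\omega\cdot m|\ge|\omega_1|/(2q)$. So all the values of $h^{-2}K$ on $\Gamma_h\cap B$ are uniformly separated. ∎

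## 3. Normal form, WKB states and caustics

Fix a KAM family and a closed ball $B_0\subset\Omega$. Let $\vartheta$ be the Maslov class of the tori, and put $e_I=(2\pi)^{-d/2}e^{iI\cdot\theta/h}$ for $I\in\Gamma_h$.

We use the standard quantization of $\chi$ [CdV1, Po, HS]. It is a semiclassical Fourier integral operator $U$, microlocally unitary near $\mathbb T^d\times B_0$, which satisfies there
$$h^2HU=U\operatorname{Op}_h^w(K+R+h^2r_2+h^3r_3+\cdots)\tag{3.1}$$
with real smooth $r_j$. There is no term of order $h$, because the subprincipal symbol of $H$ vanishes. The *WKB states* are the normalized functions $u_I=Ue_I+O(h^\infty)$, $I\in\Gamma_h\cap B_0$. They are orthonormal up to $O(h^\infty)$. If $R=0$, then
$$\|(H-h^{-2}K(I))u_I\|_{L^2}\le C.\tag{3.2}$$

Call a compact set $\mathcal D'\subset\mathcal D\cap B_0$ *Diophantine* if, for some $\gamma,\tau>0$,
$$|k\cdot\nabla K(I)|\ge\gamma|k|^{-\tau}\qquad(I\in\mathcal D',\ k\in\mathbb Z^d\setminus0).\tag{3.3}$$

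If (i) holds at the centre of $B_0$ and $B_0$ is small, then almost every $I\in B_0$ satisfies such an inequality. Indeed, (i) applied to lines and compactness give $r_0\ge1$ with the following property: for each unit vector $e$, one of the functions $\partial_e^r(e\cdot\nabla K)$, $0\le r\le r_0$, is uniformly bounded away from zero on $B_0$. The sublevel set estimate gives
$$\operatorname{mes}\{|e\cdot\nabla K|\le s\}\le Cs^{1/r_0}.$$
Now take $\tau=dr_0$, sum over $k$, and let $\gamma\to0$.

**Lemma 3.1.** *Let $\mathcal D'$ be Diophantine. One can choose $U$ and real functions $F_h=K+O(h^2)$ in $C^\infty(B_0)$ so that*
$$(h^2H-F_h(I))u_I=O(h^\infty)\tag{3.4}$$
*in every Sobolev norm, uniformly for $I\in\Gamma_h\cap B_0$ with $\operatorname{dist}(I,\mathcal D')\le\sqrt d\,h$.*

This is the quasimode construction of [CdV1, Po]. We recall it because we need the smoothness of $F_h$.

*Proof.* Conjugation by $\exp(ih^{j-1}\operatorname{Op}_h^w a)$, $j\ge2$, adds $\{K+R,a\}$ to $r_j$ and leaves the earlier terms unchanged. Let $\beta$ be an even cutoff supported in $(-1/2,1/2)$ and equal to one near zero. Writing $r_j=\sum r_{j,k}(I)e^{ik\cdot\theta}$, take
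$$a=-\sum_{k\ne0}\frac{1-\beta(|k|^\tau k\cdot\nabla K/\gamma)}{ik\cdot\nabla K}\,r_{j,k}(I)\,e^{ik\cdot\theta}.$$
The series converges in $C^\infty$. By (3.3), the new coefficient is $r_{j,0}(I)$ plus a function flat on $\mathbb T^d\times\mathcal D'$. Iterate and take Borel sums. A flat symbol applied to $e_I$ is $O(h^\infty)$ when $I$ is within $O(h)$ of $\mathcal D'$. ∎

For fixed $N$, define the window
$$J_I=\{j:\ |h^2E_j-F_h(I)|<h^N/2\}.$$
The spectral theorem, (3.4) and Sobolev embedding give
$$u_I=\sum_{j\in J_I}\langle u_I,\phi_j\rangle\phi_j+O_{L^\infty}(h^\infty).\tag{3.5}$$

**Lemma 3.2.** *Let $\mathcal D'\subset B_0$ be compact, and assume that all its tori have caustics. Then $\|u_I\|_{L^\infty}\ge ch^{-1/6}$ whenever $\operatorname{dist}(I,\mathcal D')\le\sqrt d\,h$.*

*Proof.* Choose $I'\in\mathcal D'$ within $\sqrt d\,h$ of $I$, and a point of $\Lambda_{I'}$ where the projection is singular. These points form a compact set, so it suffices to argue locally.

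Multiplication by $e^{it|x|^2/2h}$ in local coordinates does not change the sup norm. For suitable $t$ it turns $\Lambda_{I'}$ locally into $\{x=\nabla S(\xi)\}$. Let $(x_0,\xi_0)$ be the singular point. After a rotation, the first row and column of $\nabla^2S(\xi_0)$ vanish.

Let $v$ be the resulting function, cut off to a small neighbourhood of $x_0$. Near $\xi_0$, its unitary semiclassical Fourier transform is $a(\xi)e^{-iS(\xi)/h}$, where $a$ is bounded in $C^1$ and $|a(\xi_0)|\ge c$. The difference $I-I'=O(h)$ only changes $a$.

Take a bump function $\beta\ge0$ and put
$$m(\xi)=\beta\Big(\frac{(\xi-\xi_0)_1}{\delta h^{1/3}},\ \frac{(\xi-\xi_0)'}{\delta h^{1/2}}\Big).$$
On the support of $m$, the phase $x_0\cdot\xi-S(\xi)$ varies by $O(\delta^2h)$. For small fixed $\delta$,
$$|m(hD)v(x_0)|\ge ch^{-d/2}h^{1/3}h^{(d-1)/2}=ch^{-1/6}.$$
The convolution kernel of $m(hD)$ has bounded $L^1$ norm, so the lemma follows. ∎

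**Lemma 3.3.**

(a) *An invariant Lagrangian torus without caustics covers $M$, and its geodesics have no conjugate points.*

(b) *If a Liouville torus has caustics, so do the nearby ones.*

(c) *If the flow is integrable and $g$ is not flat, some Liouville torus has caustics.*

*Proof.* In (a) the projection is a local diffeomorphism of closed manifolds. Along each geodesic, the tangent planes give a symmetric solution of the Riccati equation for all time, which excludes conjugate points.

For (b), the tangent planes along a geodesic meet the vertical at isolated times and with positive crossing form [Du]. The Maslov index over a short interval around a crossing is thus nonzero, and this persists under perturbation.

Part (c) is the argument of [TZ1]. Liouville tori are dense by Sard's theorem, and having conjugate points is an open condition. If no torus has caustics, then by (a) $M$ is covered by a torus and has no conjugate points. It is then flat by the theorem of Hopf and Burago–Ivanov [BI]. ∎

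## 4. Algebraic independence and generic tori

**Lemma 4.1.** *Write $I=(y,z)\in\mathbb R^{d-1}\times\mathbb R$. Assume $\partial_zK(I^0)\ne0$, and let $z=A(y)$ be the level surface through $I^0=(y^0,z^0)$. If the Taylor coefficients $a_\alpha$ of $A$ at $y^0$ are algebraically independent over $\mathbb Q$, then $K$ is generic at $I^0$.*

*Proof.* If (i) fails, an algebraic arc satisfies $z(t)=\hat A(y(t))$. After reparametrization, its coefficients lie in a field $\mathbb F$ of finite transcendence degree over $\mathbb Q$. If (ii) fails, a nonzero affine field $Z$ is formally tangent to the graph. Its coefficients and those of $y^0$ also lie in such a field $\mathbb F$. In both cases we have a system of polynomial identities in the $a_\alpha$ over $\mathbb F$.

The transcendence degree of $\mathbb F(a_\beta:|\beta|<r)$ over $\mathbb Q(a_\beta:|\beta|<r)$ is nonincreasing in $r$, so it stabilizes. For large $r$, the $a_\alpha$ with $|\alpha|\ge r$ are therefore algebraically independent over $\mathbb F(a_\beta:|\beta|<r)$. The identities persist when these $a_\alpha$ are replaced by arbitrary numbers.

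In the first case this gives $(y(t)-y^0)^\alpha=0$ for $|\alpha|\ge r$, so the arc is constant. In the second case $Z$ is tangent to the graph of every polynomial with a given $(r-1)$-jet at $y^0$. Such polynomials have arbitrary 1-jets at any $y\neq y^0$, so $Z=0$. Both conclusions are contradictions. ∎

**Lemma 4.2.** *There is an analytic metric on $\mathbb T^d$ with integrable geodesic flow for which $\rho=1$, and for which an open set of Liouville tori have fold caustics and project into a strip $\mathbb T^{d-1}\times(a,b)$. At almost every torus, $\det\nabla^2K\neq0$.*

*Proof.* Let $x$ be the last coordinate, $\zeta$ its dual variable, and $y\in\mathbb R^{d-1}$ the other momenta. Take
$$|\xi|^2=w(x)^{-2}\zeta^2+q_x(y),\qquad q_x(y)=|y|^2+\delta\sum_{i\le j}e^{\beta_{ij}\cos x}y_iy_j.$$
Here $w>0$ is periodic and analytic, $\delta>0$ is small, and the $\beta_{ij}>0$ are rationally independent. The coefficients of $q_x$ are algebraically independent functions of $x$.

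The $y_i$ are commuting integrals. Up to a null set, $S^*\mathbb T^d$ is covered by countably many connected charts of tori in which the remaining action is
$$A(y)=c\int_{J(y)}w(x)\sqrt{1-q_x(y)}\,dx.$$
Here $J(y)$ is a component of $\{x:q_x(y)<1\}$, and $A$ is analytic. When $J(y)$ is a proper interval, its endpoints give fold caustics. This happens for an open set of $y$.

Fix a chart, a point $y^0\neq0$ in it, and $r$. We claim that the linear map from $w$ to the $r$-jet of $A$ at $y^0$ is onto. Suppose that a linear functional $\ell$ on jets annihilates its image. By approximation, $\ell(\sqrt{1-q_x})=0$ for $x$ in an interval. For a general quadratic form $q$,
$$\ell(\sqrt{1-q})=(1-q(y^0))^{1/2-r}P(q)$$
with $P$ a polynomial, and algebraic independence gives $P=0$. Taking $q=t(v\cdot y)^2$ and expanding in $t$ shows that $\ell$ annihilates all even polynomials. These have arbitrary $r$-jets at $y^0\ne0$, so $\ell=0$.

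Let $w$ range over the positive elements of a Banach space of periodic analytic functions containing the trigonometric polynomials. By the claim and Baire's theorem, we can choose $w$ so that in every chart the Taylor coefficients of $A$ at $y^0$ are algebraically independent. By analyticity, the same holds at almost every $y$. Lemma 4.1 and homogeneity give $\rho=1$. At these points $\det\nabla^2A\ne0$, which implies $\det\nabla^2K\ne0$ since $K$ is homogeneous of degree two. ∎

## 5. Proof of Theorems 2 and 3

*Proof of Theorem 2.* The first assertion is Lemma 3.3(c). Let $\Lambda_{I^0}$ have caustics and satisfy (i). Choose $B_0$ so small that all its tori have caustics and almost all satisfy a Diophantine inequality. Given $\epsilon$, take $N$ from Proposition 2.3(a) and a Diophantine set $\mathcal D'\subset B_N$ of positive measure.

At least $h^{-d}\operatorname{mes}\mathcal D'$ points of $\Gamma_h$ lie within $\sqrt d\,h$ of $\mathcal D'$. By (2.4) with $F=F_h$, we can select $ch^{-d+\epsilon}$ of them with pairwise disjoint windows. By Weyl's law, these windows contain $O(h^{-d})$ indices in total. So one of them has $\#J_I\le Ch^{-\epsilon}$. Lemma 3.2 and (3.5) give
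$$ch^{-1/6}\le(\#J_I)^{1/2}\max_{j\in J_I}\|\phi_j\|_{L^\infty}.\tag{5.1}$$
Since $E_j\asymp h^{-2}$ on $J_I$, letting $h\to0$ proves (1.3). ∎

*Proof of Theorem 3.* Each generic point is the centre of a ball $B_N$ given by Proposition 2.3(b), in which almost every point satisfies a Diophantine inequality. Countably many such balls suffice. Nonresonant invariant tori are orbit closures, so any two are equal or disjoint.

By inner regularity we can therefore choose finitely many Diophantine sets $\mathcal D_1,\dots,\mathcal D_n$ of positive measure with the following properties:

- each $\mathcal D_i$ lies in one of the balls, with constants $L_i,N_i$;
- their unions of tori are disjoint compact subsets of $\{|\xi|<1\}$;
- together these fill a proportion at least $\rho-\eta/2$ of its volume.

Apply Lemma 3.1 to each $\mathcal D_i$. For small $h$, the triple $(h,F_h,\Gamma_h)$ is $N_i$-admissible. From the points of $\Gamma_h$ within $\sqrt d\,h$ of $\mathcal D_i$, discard those which occur as $I_1$ in a tuple (2.5). Call the remaining points *good*. By Proposition 2.3(b), their number is at least
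$$h^{-d}\operatorname{mes}\mathcal D_i-h^{-d+1/4}.\tag{5.2}$$

Form the windows $J_I$ with $N=N_i$. An index $j$ lies in the windows of fewer than $L_i$ good points of $\mathcal D_i$, since $L_i$ such points would satisfy (2.5). Let $S_j$ consist of the states $u_I$, over all $i$, with $I$ good and $j\in J_I$. Then $\#S_j\le L=\sum L_i$.

States from different sets $\mathcal D_i$ have disjoint microsupports, so the whole system is orthonormal up to $O(h^\infty)$. For small $h$, all windows lie below $E=h^{-2}$. By (3.5), the double sum in (1.5) equals the number of good points up to $O(h^\infty)$. The tori of $\mathcal D_i$ have total volume $(2\pi)^d\operatorname{mes}\mathcal D_i$, and
$$\mathcal N(E)\sim(2\pi h)^{-d}\operatorname{vol}\{|\xi|<1\}.$$
So (5.2) gives (1.5).

Finally, $\sum_{I\text{ good}}\#J_I\le L\mathcal N(E)$. Hence at least $ch^{-d}$ good points have $\#J_I\le C$. If the tori have caustics, (5.1) gives for each such point an index $j\in J_I$ with $\|\phi_j\|_{L^\infty}\ge ch^{-1/6}$. Each index arises at most $L$ times. This holds for all small $h$, which proves (1.6). ∎

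*Proof of Corollary 2.* Put $m_j=\sum_{u\in S_j}|\langle\phi_j,u\rangle|^2$, so that $m_j\le1+o(1)$.

(a) Take $\eta=\rho/2$. By (1.5), $m_j\ge\rho/4$ for at least $\rho\mathcal N(E)/5$ indices. Any set of density one contains one of these for all large $E$. We obtain a sequence with
$$|\langle\phi_j,u_I\rangle|^2\ge\rho/(4L),\qquad I\to I^*\in\mathcal D_i.$$
Let $a$ be a symbol equal to one near $\Lambda_{I^*}$. Then $\operatorname{Op}_h(a)u_I=u_I+o(1)$, so $\|\operatorname{Op}_h(a)^*\phi_j\|^2\ge\rho/(4L)-o(1)$. Every semiclassical measure of this sequence thus gives positive mass to $\Lambda_{I^*}$. This torus has Liouville measure zero in its energy surface.

(b) By (1.5) and Markov's inequality, $m_j\ge1-\sqrt\eta$ outside a proportion $\sqrt\eta+o(1)$ of the indices. This gives the approximation. Over one eigenspace, the set $S_j$ is fixed and $\sum m_j\le L$. In an eigenspace of dimension greater than $4L$, at least half of the indices therefore have $m_j<1/2$. Renaming $\eta$ and $L$ completes the proof.

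(c) The strip of Lemma 4.2 embeds in $\mathbb R^d$, hence in $M$. Extend its metric to $M$. Choose a generic torus over the strip with fold caustics and $\det\nabla^2K\ne0$, and take $N$ from Proposition 2.3(b).

We use Pöschel's theorem [Pö]: a sufficiently $C^\infty$-small perturbation of an analytic $K$ with nondegenerate Hessian has a normal form (1.4), with the new Hamiltonian and the new embedding as close to the old ones as we wish in any given $C^r$ norm, and with Diophantine tori of almost full measure.

For all nearby metrics we thus have $\|K'-K\|_{C^N}\le1/(2N)$ and a Diophantine set of positive measure in $B_N$. Its tori still have caustics, since folds are stable. The corresponding $F_h$ are $N$-admissible for small $h$. This is all that was used in the proofs of Theorem 3 and of (a). ∎

## 6. Proof of Theorem 1

Let $G^t$ be the geodesic flow on $S^*M$ and $\Phi^t$, $t\in\mathbb R^2$, the joint flow, so that $G^s=\Phi^{(s,0)}$. In Lemmas 6.1 and 6.2 we assume that (1.3) fails, so that for some eigenbasis
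$$\|\phi_j\|_{L^\infty}\le CE_j^a,\qquad 0\le a<1/12.\tag{6.1}$$

**Lemma 6.1.** *Near every Liouville torus with caustics, $\sqrt K$ is a real multiple of an integer linear form. Consequently $G^t$ acts there by a translation independent of the torus, and is periodic.*

*Proof.* Otherwise Lemma 2.4 applies on a disc all of whose tori have caustics. For arbitrarily small $h$ it gives $P\ge h^{-2+\epsilon}$ states $u_l$ with uniformly separated quasi-eigenvalues $\mu_l=h^{-2}K(I_l)$. By (3.2),
$$\sum_j(1+|E_j-\mu_l|^2)\,|\langle u_l,\phi_j\rangle|^2\le C.$$
Lemma 3.2, Cauchy–Schwarz and (6.1) yield
$$ch^{-1/3}\le\|u_l\|_{L^\infty}^2\le C\sum_j\frac{E_j^{2a}}{1+|E_j-\mu_l|^2}.$$

Now sum over $l$. By separation, $\sum_l(1+|E_j-\mu_l|^2)^{-1}$ is bounded. It is $O(h^{-2}E_j^{-2})$ when $E_j\ge Ch^{-2}$. Since $E_j\asymp j$, we obtain
$$h^{-2+\epsilon-1/3}\le Ch^{-2-4a}.$$
For small $\epsilon$ this contradicts $a<1/12$. ∎

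Let $\mathcal C\subset S^*M$ be the open set of covectors whose geodesics have a pair of conjugate points. By Lemma 3.3(a), Lemma 6.1 applies to every Liouville torus meeting $\mathcal C$.

For $T>0$, let $O_T$ be the interior of the fixed set of $G^T$. On its closure $dG^T=\mathrm{id}$, so
$$\overline{O_T}\subset\mathcal C.\tag{6.2}$$

**Lemma 6.2.** *$O_T\cap\mathcal U$ is relatively closed in $\mathcal U$.*

*Proof.* Let $z\in\overline{O_T}\cap\mathcal U$. Choose a short curve $z(c)$ in $\mathcal C\cap\mathcal U$ with $p_2(z(c))=c$ and $z(c_0)=z$. The map $(t,c)\mapsto\Phi^tz(c)$ gives local coordinates near $z$. In particular, the stabilizers of the points $z(c)$ in $\mathbb R^2$ are uniformly discrete.

Since $G^T$ fixes $z$ and preserves $p_2$,
$$G^Tz(c)=\Phi^{(\tau_1(c),\tau_2(c))}z(c),\qquad\tau(c_0)=0,\tag{6.3}$$
with $\tau$ smooth. We claim that $\tau_2\equiv0$.

Otherwise, let $Y$ be a component of $\{\tau_2\ne0\}$. It has an endpoint at which $\tau_2=0$. By Sard's theorem, $Y$ contains a regular value $c'$ of $p_2|_{S^*M}$. Lemma 6.1 gives $T'>0$ with $G^{T'}z(c')=z(c')$.

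The set $Y'=\{c\in Y:G^{T'}z(c)=z(c)\}$ is closed in $Y$. For $c\in Y'$, the stabilizer of $z(c)$ contains the independent vectors
$$(T',0)\quad\text{and}\quad(\tau_1(c)-T,\ \tau_2(c)).\tag{6.4}$$
So $z(c)$ lies on a Liouville torus. By Lemma 6.1, $G^{T'}$ is a constant translation near that torus, hence the identity there. Thus $Y'$ is also open, and $Y'=Y$.

By (6.4), the stabilizer is a lattice of covolume at most $T'|\tau_2(c)|$ for every $c\in Y$. This tends to zero at the endpoint, contradicting uniform discreteness. The claim follows.

Now (6.3) exhibits a smooth family of closed geodesics of lengths $T-\tau_1(c)$. By the first variation formula, the length is constant. So $\tau\equiv0$ and $z\in O_T$. ∎

*Proof of Theorem 1(a).* Suppose that $g$ is not flat and (6.1) holds. Lemmas 3.3(c) and 6.1 show that some $O_T$ is nonempty. Hence $\mathcal C\ne\emptyset$ by (6.2).

A component of $\mathcal U\cap S^*M$ which meets $\mathcal C$ contains a Liouville torus meeting $\mathcal C$. By Lemmas 6.1 and 6.2, the whole component lies in some $O_T$. By (6.2), its closure lies in $\mathcal C$ and consists of periodic points.

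There are finitely many such components, and $\mathcal U$ is dense. So $\mathcal C$ is the union of their closures, and it is both open and closed. Hence $\mathcal C=S^*M$ and all geodesics are closed. ∎

*Proof of Theorem 1(b).* By Wadsley's theorem [Be], the geodesics have a common period, which we normalize to $2\pi$. By [We, CdV2],
$$\sqrt H=A+Q.$$
Here $A>0$ and $Q$ are functions of $H$, all but finitely many eigenvalues of $A$ lie in $\mathbb Z+\alpha$ for a fixed $\alpha$, and $Q$ is a classical pseudodifferential operator of order $-1$.

We claim that if a self-adjoint classical operator $B$ of order zero is a function of $H$, then its principal symbol $b$ is constant.

Write $B\phi_j=b_j\phi_j$. Let $\psi$ be a polynomial which is nonnegative on an interval containing the spectrum of $B$. Since the eigenbasis is bounded,
$$\sum_j\psi(b_j)e^{-tE_j}|\phi_j(x)|^2\le C\sum_j\psi(b_j)e^{-tE_j}.$$
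The two sums are the kernel on the diagonal and the trace of $\psi(B)e^{-tH}$. Their leading asymptotics as $t\to0$ give
$$\int_{S_x^*M}\psi(b)\le C'\int_{S^*M}\psi(b).\tag{6.5}$$
By approximation, (6.5) holds for every continuous $\psi\ge0$.

The symbol $b$ is invariant under $G^t$. If it is not constant, it takes a regular value $c$, and a component of $\{b=c\}\subset S^*M$ is an invariant Lagrangian torus. All geodesics have conjugate points, so this torus has caustics by Lemma 3.3(a). This means that, for some $x$, the restriction of $b$ to the circle $S^*_xM$ has a critical point with value $c$.

Take $0\le\psi\le1$ equal to one on $[c-\delta,c+\delta]$ and supported in $[c-2\delta,c+2\delta]$. The left side of (6.5) is at least a constant times $\sqrt\delta$, while the right side is $O(\delta)$. This proves the claim.

Apply the claim successively to $A^r\big(Q-\sum_{s<r}c_sA^{-s}\big)$, $r=1,2,\dots$. We obtain constants $c_s$ such that $Q-\sum_{s\le r}c_sA^{-s}$ has order $-r-1$ for every $r$. On the eigenspace $A=k+\alpha$, the spectrum of $H$ therefore has diameter $O(k^{-\infty})$. ∎

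*Proof of Corollary 1.* By Theorem 1, a non-flat surface satisfying (1.2) has all its geodesics closed and has the clustering in (b). Thus $M=S^2$ or $\mathbb{RP}^2$ [Be].

In the second case $g$ has constant curvature [Pr]. The principal symbol of $2AQ$ is then, up to an additive constant, the average of $V$ over geodesics [We]. This average is constant by the claim above, so $V$ is constant by Funk's theorem. The zonal harmonics of even degree then violate (1.2). ∎
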